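\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Cdim}{Cdim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BE}{\mathbb E}
\newcommand{\BP}{\mathbb P}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}

\begin{document}

\title{Liouville quantum gravity does not change conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Liouville quantum gravity (LQG) metric changes the Hausdorff dimension of a set, by the KPZ formula when the set is independent of the field. We prove that it does not change conformal dimension. For each $\gamma\in(0,2)$, almost surely, every connected subset of the $\gamma$-LQG sphere, and in particular of the Brownian sphere, has the same conformal dimension in the LQG metric as in the round metric. The subset may depend on the field in any way. More precisely, given $\varepsilon>0$ and a metric $\rho$ quasisymmetric to either one of the two metrics, we construct a metric quasisymmetric to the other which is at most a constant times $\rho^{1-\varepsilon}$. The case of the whole sphere contains the theorem of Miller and Tian that the Brownian sphere has conformal dimension $2$, as well as their conjecture for general $\gamma$. The same results hold for the exponential metrics of log-correlated Gaussian fields in every dimension.
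\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the \emph{$\gamma$-Liouville quantum gravity (LQG) sphere}, $\gamma\in(0,2)$. It is the Riemann sphere $\widehat\BC$ equipped with a random length metric $D_\Phi$, obtained by exponentiating a variant $\Phi$ of the Gaussian free field \cite{DMS,DDDF,GM}. For $\gamma=\sqrt{8/3}$ it is the \emph{Brownian sphere}, the scaling limit of uniform random planar maps \cite{LG,Mie}, in its conformal embedding \cite{MS}. The same space thus carries two natural metrics, $D_\Phi$ and the round metric $d$. They induce the same topology, but they give different Hausdorff dimensions to the same set. For sets independent of the field, the two dimensions are related by the quadratic \emph{KPZ formula} \cite{GP}. For sets built from the field, such as geodesics, that formula need not hold.

Two metrics $\rho$ and $\rho'$ on a set $K$ are \emph{quasisymmetric} to one another if, for some homeomorphism $\omega$ of $[0,\infty)$,
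\[
\frac{\rho'(x,y)}{\rho'(x,z)}\le\omega\Bigl(\frac{\rho(x,y)}{\rho(x,z)}\Bigr),\qquad\forall\text{ distinct }x,y,z\in K.
\]
They are \emph{power quasisymmetric} if one can take $\omega(t)=C(t^a\vee t^{1/a})$ with $a,C\ge1$. On connected spaces the two notions agree (\cite{TV}; see \cite[Theorem 11.3]{Hei}). The metrics quasisymmetric to $\rho$ form its \emph{conformal gauge}. Pansu's \emph{conformal dimension} $\Cdim(K,\rho)$ is the infimum of $\dim_H(K,\rho')$ over this gauge; see \cite{MaT}.

Miller and Tian \cite{MT1} proved that the Brownian sphere has conformal dimension $2$, and conjectured the same for all $\gamma\in(0,2)$. The number $2$ is both the topological dimension of the sphere and the conformal dimension of its round metric. Our main result shows that the second description extends to all connected subsets: the KPZ relation for conformal dimension is the identity, and it requires no independence.

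\begin{theorem}\label{thm:main}
Let $\gamma\in(0,2)$ and let $(\widehat\BC,\Phi)$ be a $\gamma$-LQG sphere. Almost surely,
\[
\Cdim(K,D_\Phi)=\Cdim(K,d)\qquad\text{for every connected set }K\subset\widehat\BC .
\]
\end{theorem}

This is not because the two gauges coincide. The Brownian sphere embeds quasisymmetrically into no doubling space \cite{Tro}, and two independent Brownian spheres are not quasisymmetrically equivalent \cite{MT3}. What we prove is that the two gauges are interlaced, up to an arbitrarily small loss in the exponent.

\begin{theorem}\label{thm:gauge}
In the setting of Theorem~\ref{thm:main}, the following holds almost surely. Let $(d_1,d_2)$ be either $(d,D_\Phi)$ or $(D_\Phi,d)$. Let $K\subset\widehat\BC$ be any set, let $\rho$ be a metric on $K$ power quasisymmetric to $d_1$, and let $\varepsilon\in(0,1)$. Then there are a metric $\rho'$ on $K$ power quasisymmetric to $d_2$ and a constant $C$ such that
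\[
\rho'(x,y)\le C\rho(x,y)^{1-\varepsilon},\qquad\forall x,y\in K.
\]
\end{theorem}

The bound is pointwise, so Theorem~\ref{thm:main} also holds for the conformal dimensions defined with packing or Minkowski dimension. It holds for disconnected sets if conformal dimension is defined using power quasisymmetries.

Either metric can now be used to compute the conformal dimension of the other.

\begin{corollary}\label{cor:examples}
For each $\gamma\in(0,2)$, the following hold almost surely.
\begin{enumerate}
\item The $\gamma$-LQG sphere has conformal dimension $2$. Moreover, for each $\varepsilon\in(0,1)$ there is a metric $\rho'$ in its gauge for which the identity $(\widehat\BC,d)\to(\widehat\BC,\rho')$ is $(1-\varepsilon)$-H\"older.
\item Every non-constant $D_\Phi$-geodesic has conformal dimension $1$ in the round metric. Moreover, for each $\varepsilon>0$ there is a single metric in the gauge of the round sphere in which all $D_\Phi$-geodesics have Hausdorff dimension at most $1+\varepsilon$.
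\item Every quasisymmetric copy of the Sierpi\'nski gasket in $(\widehat\BC,d)$ has conformal dimension $1$ with respect to $D_\Phi$. Every quasisymmetric copy of the standard Sierpi\'nski carpet has the same conformal dimension with respect to $D_\Phi$ as the standard carpet.
\item The conformal dimensions of the non-degenerate continua in $(\widehat\BC,D_\Phi)$ form exactly the interval $[1,2]$.
\end{enumerate}
\end{corollary}

In connection with (2), recall that LQG geodesics have Euclidean Hausdorff dimension strictly larger than $1$ \cite{FG}.

Our argument uses neither conformal moduli nor the exact solvability of the Brownian sphere, and it is not restricted to dimension two. Analogues of the LQG metric on $\BR^m$ were constructed as subsequential limits in \cite{DGZ}, and shown in \cite{CZ} to satisfy the axioms of a \emph{weak exponential metric} (see Section~\ref{sub:lqg}).

\begin{theorem}\label{thm:highdim}
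Let $m\ge2$ and $\gamma\in(0,\sqrt{2m})$. Let $D_h$ be a weak $\gamma$-exponential metric of the log-correlated Gaussian field $h$ on $\BR^m$. Then Theorems~\ref{thm:main} and~\ref{thm:gauge} hold for $D_h$, the Euclidean metric, and bounded sets $K\subset\BR^m$. In particular, $\Cdim([0,1]^m,D_h)=m$ almost surely.
\end{theorem}

All of these results come from a deterministic theorem. We call a pair of metrics \emph{tame} if they are bi-H\"older equivalent and, around every point, they are uniformly bi-H\"older equivalent after rescaling on all but a small proportion of annuli. Definition~\ref{def:tame} makes this precise.

\begin{theorem}\label{thm:det}
Let $d$ and $D$ be metrics on a set $X$ inducing the same topology, with $D$ a length metric. Suppose that $(d,D)$ is tame on a compact set $E$. Then the conclusions of Theorems~\ref{thm:main} and~\ref{thm:gauge} hold for $d$, $D$, and all $K\subset E$.
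\end{theorem}

Earlier results on the conformal dimension of random spaces concern one space at a time:
\begin{itemize}
\item The graph of Brownian motion has conformal dimension $3/2$ \cite{BHL}.
\item Fractal percolation has conformal dimension smaller than its Hausdorff dimension \cite{RS}.
\item The Brownian sphere has conformal dimension $2$ \cite{MT1}, and the Brownian tree has conformal dimension $1$ \cite{MT2}.
\end{itemize}
The closest of these to the present work is \cite{MT1}. There the lower bound is topological, and the upper bound is a first moment estimate at a typical point for a weight built from the Euclidean metric. For Theorem~\ref{thm:main}, topology gives no useful lower bound. Moreover, $K$ may consist entirely of atypical points, and the metric $\rho$ is not known explicitly.

The range of $\gamma$ in Theorem~\ref{thm:gauge} is optimal. Its conclusion implies that $D_\Phi$ is H\"older continuous with respect to $d$, and the critical ($\gamma=2$) LQG metric is not \cite{DG}. We do not know whether Theorem~\ref{thm:main} holds for $\gamma=2$, or for disconnected sets when all quasisymmetries are allowed.

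\subsection{Outline of the proof}

Fix a small $\alpha>0$. A \emph{weight} assigns a number $\sigma_n(x)$ to each $x\in K$ and each scale $\alpha^n$. It is \emph{admissible} if it sums to at least $1$ along every chain with $d_2$-steps of order $\alpha^n$ which travels a $d_2$-distance of order $\alpha^{n-1}$. An admissible weight produces a metric in the gauge of $d_2$ in which $B_{\alpha^n}(x;d_2)$ has diameter at most about $\sigma_1(x)\cdots\sigma_n(x)$. This method is due to Keith and Laakso \cite{KL} and Carrasco Piaggio \cite{CP}, and was adapted to non-doubling spaces in \cite{MT1}.

Let $\Gamma_n(x)$ be, roughly, the \emph{smallest} $\rho$-distance between two points near $x$ at $d_2$-distance $\alpha^n$. We would like to take
\begin{equation}\label{eq:outline}
\sigma_n(x)\approx\Gamma_n(x)/\Gamma_{n-1}(x),
\end{equation}
for then the product telescopes and gives a pointwise bound by $\rho$. The difficulty is admissibility. A tiny Euclidean disk can have a large LQG diameter, forming a bubble attached by a thin neck. Near such a disk, balls of one metric are far from round in the other over many consecutive scales, and $\Gamma_n(x)$ is much smaller than the $\rho$-length of a step.

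We therefore work with annuli and assume nothing about their holes. On a \emph{regular} annulus the two rescaled metrics are uniformly bi-H\"older equivalent. A chain crossing a regular annulus of the right size visits a point where $\Gamma_n$ is nearly the $\rho$-size of the whole annulus. By a covering argument, we select such annuli along the chain so that each is linked to the next without passing through a hole. The triangle inequality for $\rho$ then gives admissibility. (Covering a curve by balls at well-chosen scales is an idea of Heinonen and Koskela \cite{HK}.) Where there is no suitable annulus we set $\sigma_n=1$. Tameness ensures that this happens at few scales around \emph{every} point, so that it costs little in the exponent.

Section~\ref{sec:background} contains background and the definition of tameness. Section~\ref{sec:estimates} proves that exponential metrics are tame. Section~\ref{sec:metric} gives a short proof of the passage from weights to metrics. Section~\ref{sec:weight} constructs the weight \eqref{eq:outline}, and Section~\ref{sec:proof} deduces the results stated above.

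\section{Background on quasisymmetries and Liouville quantum gravity}\label{sec:background}

\subsection{Notations and conventions}

We write $s\preceq t$ if $s\le Ct$ for a constant $C$ whose allowed dependence is specified in context, and $s\asymp t$ if $s\preceq t\preceq s$. The open ball of a metric $D$ is $B_r(x;D)$. Euclidean balls are written $B_r(x)$, and $B_r=B_r(0)$. The distance between two sets is the infimum of the distances between their points. The \emph{internal metric} of $D$ on $U$ is the infimum of the $D$-lengths of paths in $U$. A \emph{shell} is a set $\{w\in\BR^m:s<|w|<t\}$ with $0<s<t<\infty$.

\subsection{Power quasisymmetries}

\begin{lemma}\label{lem:qs}
Let $\rho$ be power quasisymmetric to $d_1$ on $K$, with exponent $a$. Let $p\ne q$ and $y\ne z$ be points of $K$ with $d_1(y,p)\le L\,d_1(p,q)$, and put $t=d_1(y,z)/d_1(p,q)$. Then
\[
t^a\wedge t^{1/a}\preceq\frac{\rho(y,z)}{\rho(p,q)}\preceq t^a\vee t^{1/a},
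\]
with constants depending only on $L$ and the distortion function. In particular, if $(K,d_1)$ is bounded, then $\rho$ and $d_1$ are bi-H\"older equivalent.
\end{lemma}

\begin{proof}
Choose $p'\in\{p,q\}$ with $d_1(y,p')\ge d_1(p,q)/2$. Then $d_1(y,p')\asymp d_1(p,q)$, so quasisymmetry at the base point $p'$ gives $\rho(y,p')\asymp\rho(p,q)$. Now compare $\rho(y,z)$ with $\rho(y,p')$, in both directions, at the base point $y$. The last assertion follows by fixing $p$ and $q$.
\end{proof}

\subsection{Liouville quantum gravity and exponential metrics}\label{sub:lqg}

Let $m\ge2$. The \emph{log-correlated Gaussian field} $h$ on $\BR^m$ is the centered Gaussian random distribution with
\[
\Cov(\langle h,f\rangle,\langle h,g\rangle)=-\iint f(x)g(y)\log|x-y|\,dx\,dy
\]
for test functions of mean zero. Modulo additive constants, its law is invariant under translations and dilations. Write $h_r(z)$ for its average on $\partial B_r(z)$, and normalize by $h_1(0)=0$. For $m=2$ it is the whole-plane Gaussian free field.

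Let $\gamma\in(0,\sqrt{2m})$ and $Q=m/\gamma+\gamma/2$, so that $Q>\sqrt{2m}$. A weak $\gamma$-exponential metric $h\mapsto D_h$ has the following properties, for a constant $\xi>0$ \cite[Section 1.2 and Theorems 1.6, 1.7]{CZ}.
\begin{enumerate}
\item[(I)] Almost surely, $D_h$ is a length metric inducing the Euclidean topology.
\item[(II)] For each deterministic open set $U$, the internal metric of $D_h$ on $U$ is determined by $h|_U$.
\item[(III)] Almost surely, for all continuous $f$, the metric $D_{h+f}$ is obtained from $D_h$ by weighting length by $e^{\xi f}$.
\item[(IV)] For each $z$, almost surely $D_{h(\cdot+z)}=D_h(\cdot+z,\cdot+z)$.
\item[(V)] The laws of the metrics
\[
D^{z,r}(u,v)=r^{-\xi Q}e^{-\xi h_r(z)}D_h(z+ru,z+rv),\qquad z\in\BR^m,\ r\in(0,1],
\]
are tight in the local uniform topology, and every subsequential limit is a continuous metric. (By (III) and (IV), these laws do not depend on $z$.)
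\item[(VI)] Almost surely, $D_h$ is locally bi-H\"older equivalent to the Euclidean metric, with deterministic exponents.
\end{enumerate}
For $m=2$, the $\gamma$-LQG metric has these properties \cite{DFGPS,GM}.

We need three facts about the doubly marked $\gamma$-LQG sphere $(\widehat\BC,\Phi;0,\infty)$. First, its field is obtained from $h$ by replacing the circle average process about $0$ by another continuous process \cite{DMS}. Hence $\Phi=h+f$ with $f$ continuous on $\BC\setminus\{0\}$. Second, the law of the marked surface is unchanged if the marked points are replaced by two independent samples from its area measure, which has no atoms \cite[Proposition A.13]{DMS}. Third, the metric does not depend on the conformal coordinate in which the surface is presented, even a random one \cite[Theorem 1.1]{Dev}. Fixing the total area only multiplies the metric by a constant, so the normalization plays no role here.

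\subsection{Regular annuli and tame pairs}\label{sub:tame}

Let $X$ be a set with at least two points. Let $d$ and $D$ be metrics on $X$ inducing the same topology, with $D$ a length metric. For $x\in X$ and $0<r<\diam(X;d)/2$, put
\[
A(x,r)=\{y:r/100\le d(x,y)\le100r\},\qquad\varphi(x,r)=\inf\{D(x,y):d(x,y)\ge r\}.
\]
Then $\varphi(x,r)$ is positive, finite, and non-decreasing in $r$.

\begin{definition}\label{def:regular}
Let $M\ge1$ and $\chi\in(0,1)$. The annulus $A(x,r)$ is \emph{$(M,\chi)$-regular}, with \emph{size} $\ell>0$, if
\[
M^{-1}\Bigl(\frac{d(u,v)}r\Bigr)^{1/\chi}\le\frac{D(u,v)}\ell\le M\Bigl(\frac{d(u,v)}r\Bigr)^{\chi},\qquad\forall u,v\in A(x,r).
\]
\end{definition}

\begin{definition}\label{def:tame}
The pair $(d,D)$ is \emph{tame} on a compact set $E\subset X$ if, for some $\chi\in(0,1)$, the following hold.
\begin{enumerate}
\item[(a)] There is $C$ such that $C^{-1}d(x,y)^{1/\chi}\le D(x,y)\le Cd(x,y)^\chi$ whenever $x\in E$, $y\in X$ and $d(x,y)\le1/C$.
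\item[(b)] For each $\delta>0$ there are $M$ and $k_0$ such that, for all $x\in E$ and $T\ge k_0$,
\[
\sum_{k=k_0}^T\Bigl(1+\log\frac{\varphi(x,2^{-k})}{\varphi(x,2^{-k-1})}\Bigr)\mathbf 1\{A(x,2^{-k})\text{ is not }(M,\chi)\text{-regular}\}\le\delta T.
\]
\end{enumerate}
\end{definition}

Condition (b) says that the irregular annuli account for few scales, whether scales are counted with $d$ or with $D$. One may decrease $\chi$ at the price of increasing $C$ and $M$. Hence a pair which is tame on finitely many compact sets is tame on their union.

The \emph{radial coordinate} of $A(x,r)$ is the function $g$ on $X$ obtained by truncating $d(x,\cdot)/r$ to the interval $[1/100,100]$.

\begin{lemma}\label{lem:annulus}
Let $A(x,r)$ be $(M,\chi)$-regular, with size $\ell$ and radial coordinate $g$. With constants depending only on $M$ and $\chi$:
\begin{enumerate}
\item $\diam(A(x,r);D)\preceq\ell$;
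\item $d(u,v)\succeq r|g(u)-g(v)|^{1/\chi}$ and $D(u,v)\succeq\ell|g(u)-g(v)|^{1/\chi}$ for all $u,v\in X$;
\item $\varphi(x,r/2)\succeq\ell$ and $\varphi(x,r)-\varphi(x,r/2)\preceq\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion (1) and the first half of (2) are immediate. If $g(u)\ne g(v)$, every path from $u$ to $v$ contains points $u',v'\in A(x,r)$ with $d(x,u')=rg(u)$ and $d(x,v')=rg(v)$. Its $D$-length is at least $D(u',v')$, which gives the second half of (2). Taking $u=x$ gives the first half of (3). Finally, a path from $x$ to $\{d(x,\cdot)\ge r/2\}$ meets $A(x,r)$, and $A(x,r)$ contains a point at $d$-distance $r$ from $x$ because $X$ is connected. So (1) gives the second half of (3).
\end{proof}

\section{Estimates for exponential metrics}\label{sec:estimates}

In this section $h$ and $D_h$ are as in Section~\ref{sub:lqg}. Our goal is Proposition~\ref{prop:tame}, which says that $D_h$ and the Euclidean metric form a tame pair. We first decouple the field across scales, then estimate the metric in one shell, and finally take a union bound over centers.

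\subsection{Decoupling across scales}

Near-independence of events in concentric shells is a standard tool \cite{GMloc,CZ}. We need a version for unbounded random variables. It comes from the following inequality of Chen, Dafnis and Paouris \cite[Theorem 1]{CDP}. Let $X_1,\dots,X_T$ be jointly Gaussian centered vectors whose joint covariance matrix is at most $q$ times its block diagonal part, as quadratic forms. Then $\BE\prod_kF_k(X_k)\le\prod_k\BE[F_k(X_k)^q]^{1/q}$ for all measurable $F_k\ge0$.

\begin{lemma}\label{lem:decouple}
For each shell $\BA$ there is $q\ge1$ with the following property. Let $z\in\BR^m$, and let $F_1,\dots,F_T\ge0$ be random variables such that $F_k$ is determined by $h|_{z+2^{-k}\BA}$ modulo additive constants. Then
\[
\BE\prod_{k=1}^TF_k\le\prod_{k=1}^T\BE[F_k^q]^{1/q}.
\]
\end{lemma}

\begin{proof}
We may take $z=0$. For a test function $f$ of mean zero, put
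\[
\|f\|^2=\Var\langle h,f\rangle=c_m\int|\widehat f(w)|^2|w|^{-m}\,dw.
\]
Fix a shell $\BA'\supset\overline\BA$. If $f$ is supported in $\BA$ and $\psi$ is smooth on $\BA'$, then multiplying $\psi$ by a fixed cutoff and using Plancherel and Cauchy--Schwarz gives
\begin{equation}\label{eq:dual}
\Bigl|\int f\psi\Bigr|\preceq\|f\|\,\|\psi\|_{C^m(\BA')}.
\end{equation}
Let $f,g$ have mean zero and support in $\BA$, and put $g_k=2^{km}g(2^k\cdot)$. Then $\|g_k\|=\|g\|$ and
\[
\Cov(\langle h,f\rangle,\langle h,g_k\rangle)=-\iint f(x)g(y)\bigl(\log|x-2^{-k}y|-\log|x|\bigr)\,dx\,dy.
\]
For large $k$, the kernel and its derivatives of order at most $2m$ are $O(2^{-k})$ on $\BA'\times\BA'$. Applying \eqref{eq:dual} in $y$ and then in $x$, we see that the covariance is $O(2^{-k})\|f\|\|g\|$. For bounded $k$ the same bound follows from Cauchy--Schwarz. By scale invariance and summation, there is $q\ge1$ such that
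\[
\Var\sum_k\langle h,f_k\rangle\le q\sum_k\Var\langle h,f_k\rangle
\]
whenever $f_k$ has mean zero and support in $2^{-k}\BA$.

The inequality of \cite{CDP} now proves the lemma when each $F_k$ depends on finitely many pairings $\langle h,f\rangle$. In general we may assume that $F_k\in L^q$. Replace $F_k$ by its conditional expectation given finitely many pairings, which does not increase its $L^q$ norm, and conclude by martingale convergence and Fatou's lemma.
\end{proof}

\subsection{Distances in a single shell}

Fix $\Lambda\ge2$ and put
\[
\BA=\{\Lambda^{-3}<|w|<\Lambda^2\},\qquad\BA_0=\{\Lambda^{-2}\le|w|\le\Lambda\}.
\]
Let $\Delta=\Delta^{z,r}$ be the internal metric of $D^{z,r}$ on $\BA$. Define
\[
\ell^-=\Delta(\partial B_{\Lambda^{-2}},\partial B_{\Lambda^{-1}}),\qquad\ell^+=\sup_P\Delta(P,\partial B_\Lambda),\qquad Y(z,r)=\log(1+\ell^+/\ell^-),
\]
where $P$ ranges over the paths in $\BA_0$ from $\partial B_{\Lambda^{-2}}$ to $\partial B_{\Lambda^{-1}}$. Given $\chi$, let $Z(z,r)$ be the least $Z\ge1$ such that
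\begin{itemize}
\item $\Delta(u,v)\le Z|u-v|^\chi$ for all $u,v\in\BA_0$, and
\item every path in $\BA$ of Euclidean diameter $t$ has $\Delta$-length at least $t^{1/\chi}/Z$.
\end{itemize}
By (II) and (III), both $Y(z,r)$ and $Z(z,r)$ are determined by $h|_{z+r\BA}$ modulo additive constants.

\begin{lemma}\label{lem:shell}
If $\chi>0$ is small enough, depending only on $m$, $\xi$ and $Q$, then for each $\Lambda$,
\[
\lim_{M\to\infty}\sup_{z,\,r\le1}\BP[Z(z,r)>M]=0\qquad\text{and}\qquad\sup_{z,\,r\le1}\BE\,e^{\lambda Y(z,r)}<\infty,\quad\forall\lambda>0.
\]
\end{lemma}

For $m=2$ this follows from \cite[Section 3]{DFGPS}. The proof below is the covering argument of \cite{DFGPS,CZ}, which we include in order to have uniformity in $r$ in every dimension.

\begin{proof}
All constants are independent of $z$ and $r$. Say that a ball $B_t(w)$ is \emph{controlled} if, for the metric $D^{z+rw,rt}$, the distance between $\partial B_{1/2}$ and $\partial B_1$ is at least $1/M$, and $\partial B_1$ has diameter at most $M$ in the internal metric of $\{1/3<|\cdot|<2\}$.

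The probability of being controlled tends to $1$ uniformly as $M\to\infty$. Indeed, by (V), with high probability the distance from $\partial B_1$ to $\partial B_{1/2}\cup\partial B_2$ exceeds some constant $c>0$, while points of $\partial B_1$ within some Euclidean distance $c'>0$ of each other are at distance less than $c$. For such points the internal distance equals the distance, and a bounded number of such steps joins any two points of $\partial B_1$.

Passing from $D^{z+rw,rt}$ to $D^{z,r}$ multiplies distances by $t^{\xi Q}e^{\xi H}$, where $H=h_{rt}(z+rw)-h_r(z)$. For $w\in B_{2\Lambda^2}$ and $t\le1$, this is a centered Gaussian variable of variance at most $\log(1/t)+O(1)$.

Let $\zeta\in(0,1]$, $\beta\ge1$, and let $T$ be a large integer. Consider the grid $(2m)^{-1}2^{-(1+\zeta)T}\BZ^m\cap B_{2\Lambda^2}$. Let $G_T$ be the event that each grid point is the center of a controlled ball of radius $2^{-j}$, for some $j\in[T,(1+\zeta)T]$, with $|H|\le\beta T\log2$. By Lemma~\ref{lem:decouple}, the probability that none of these balls around a given point is controlled is at most $p^{\zeta T}$, where $p\to0$ as $M\to\infty$. So for $M$ large enough, depending on $\zeta$ and $\beta$, the Gaussian tail bound and a union bound give
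\begin{equation}\label{eq:GT}
\BP[G_T^c]\preceq T2^{-\kappa T},\qquad\kappa=\frac{\beta^2}{2(1+\zeta)}-(1+\zeta)m.
\end{equation}
On $G_T$, choose one such ball for each grid point. The concentric balls of half the radius cover $\BA$. We claim that the following hold on $G_T$.
\begin{enumerate}
\item[(i)] Every path in $\BA$ of Euclidean diameter more than $2^{1-T}$ has $\Delta$-length at least $M^{-1}2^{-\xi(2Q+\beta)T}$.
\item[(ii)] Let $F\subset\BA$ be compact, connected, and at distance more than $3\cdot2^{-T}$ from $\partial\BA$. Let $S,S'\subset\BA$ be connected sets which meet $F$ and have Euclidean diameter more than $2^{1-T}$. Then $\Delta(S,S')\le N_FM2^{-\xi(Q-\beta)T}$, where $N_F$ is the number of grid points within distance $2^{-T}$ of $F$.
\end{enumerate}
For (i), the path runs from the inner half of a chosen ball to its boundary. For (ii), take the chosen balls meeting $F$ and discard those contained in another one. The remaining balls cover $F$ and have connected union. Two balls which meet and are not nested have intersecting boundary spheres, since $m\ge2$. So the union of the boundary spheres is connected and has $\Delta$-diameter at most $N_FM2^{-\xi(Q-\beta)T}$. Both $S$ and $S'$ meet it.

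To bound $Y$, take $\zeta=1$ and $F=\BA_0$. On $G_T$, (i) and (ii) give $Y\le C_1\beta T+C_2$, with $C_1$ independent of $\beta$. Since $\kappa/\beta\to\infty$ as $\beta\to\infty$, \eqref{eq:GT} gives all exponential moments.

To bound $Z$, take $\beta\in(\sqrt{2m},Q)$, and take $\zeta$ so small that $\kappa>0$ and $\chi_0:=\xi(Q-\beta)-3\zeta m>0$. With probability tending to $1$ uniformly as $T_0\to\infty$, the event $G_T$ occurs for all $T\ge T_0$. Assume that it does. The lower bound on lengths then follows from (i), provided $1/\chi\ge\xi(2Q+\beta)$.

For $u\in\BA_0$, let $S_T(u)$ be the boundary of a ball chosen for $G_T$ which contains $u$. Its $\Delta$-diameter is $O(2^{-\chi_0T})$. Suppose that $v\in\BA_0$ and $|u-v|\le2^{-T}$. Apply (ii) with $T'=\lceil(1+\zeta)(T+1)\rceil+1$ in place of $T$ and with $F=\overline{B_{2^{2-T}}(u)}$, so that $N_F\preceq2^{3\zeta mT}$. It shows that $S_T(u)$ is within $\Delta$-distance $O(2^{-\chi_0T})$ of both $S_{T+1}(u)$ and $S_T(v)$. The spheres $S_T(u)$ shrink to $u$ and $\Delta$ is continuous, so summing over scales gives $\Delta(u,v)\preceq|u-v|^{\chi_0}$ for $|u-v|\le2^{-T_0}$. Chaining in $\BA_0$ extends this to all pairs, with a constant depending on $T_0$. Thus $Z$ is bounded in terms of $T_0$ if also $\chi\le\chi_0$.
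\end{proof}

\subsection{Most annuli around every point are regular}

\begin{proposition}\label{prop:tame}
Almost surely, the following holds. Let $(X,d,D)$ be as in Section~\ref{sub:tame}, and let an open set $U\subset X$ be identified homeomorphically with an open subset of $\BR^m$. Suppose that each point of $U$ has a neighborhood on which $d$ is bi-Lipschitz to the Euclidean metric and $D$ is bi-Lipschitz to $D_h$. Then $(d,D)$ is tame on every compact subset of $U$.
\end{proposition}

\begin{proof}
Fix $\chi$ small enough for Lemma~\ref{lem:shell} and for (VI). Condition (a) follows from (VI).

Fix integers $\Lambda,R\ge2$ and a rational $\delta'>0$. Let $q$ be given by Lemma~\ref{lem:decouple} for $\BA$, put $\lambda=(m+2)\log2/\delta'$, and set
\[
V_k(z)=(1+Y(z,2^{-k}))\,\mathbf 1\{Z(z,2^{-k})>M'\}.
\]
By Lemma~\ref{lem:shell} and Cauchy--Schwarz, we can choose $M'$ so that $\BE\,e^{q\lambda V_k(z)}\le2$ for all $k\ge1$ and $z$. Lemma~\ref{lem:decouple} and Markov's inequality give
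\[
\BP\Bigl[\sum_{k=1}^TV_k(z)>\delta'T\Bigr]\le2^Te^{-\lambda\delta'T}=2^{-(m+1)T}.
\]
By the Borel--Cantelli lemma, almost surely for all large $T$,
\begin{equation}\label{eq:grid}
\sum_{k=1}^TV_k(z)\le\delta'T,\qquad\forall z\in(m\Lambda^2)^{-1}2^{-T}\BZ^m\cap B_R.
\end{equation}
We work on the event that this holds for all $\Lambda$, $R$ and $\delta'$.

By taking finite unions, it suffices to treat a compact set $E$ having a neighborhood $U'\subset U$ on which both bi-Lipschitz bounds hold with a constant $L$. Take $\Lambda\ge400L$, and $R$ with $E\subset B_{R-1}$. Take $k_0$ so large that \eqref{eq:grid} holds for $T\ge k_0$ and that all the balls below lie in $U'$. Let $x\in E$ and $T\ge k_0$. Choose a grid point $z$ as in \eqref{eq:grid} with $|x-z|<\Lambda^{-2}2^{-T}$, and let $r=2^{-k}$ with $k_0\le k\le T$.

We have $A(x,r)\subset z+r\BA_0$. Any path in $\BR^m$ between $u,v\in\BA_0$ has a subpath in $\BA$ of diameter at least $c(\Lambda)|u-v|$. Hence, if $Z(z,r)\le M'$, then $A(x,r)$ is $(M,\chi)$-regular with size $\ell=r^{\xi Q}e^{\xi h_r(z)}$, for some $M=M(M',L,\Lambda,\chi)$.

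Next let $s=D_h(x,\partial B_{r/\Lambda}(z))$. A path nearly realizing $s$ crosses from $\partial B_{r/\Lambda^2}(z)$ to $\partial B_{r/\Lambda}(z)$. Therefore
\[
s\ge\ell\,\ell^-\qquad\text{and}\qquad D_h(x,\partial B_{\Lambda r}(z))\le s+\ell\,\ell^+.
\]
Now $d(x,\cdot)\ge r$ on $\partial B_{\Lambda r}(z)$, while $d(x,\cdot)<r/2$ on $\overline{B_{r/\Lambda}(z)}$. As $D$ is a length metric, it follows that $\varphi(x,r)\le L(s+\ell\,\ell^+)$ and $\varphi(x,r/2)\ge s/L$. Thus
\[
\varphi(x,r)/\varphi(x,r/2)\le L^2e^{Y(z,r)}.
\]
By \eqref{eq:grid}, the sum in condition (b) is at most $(1+2\log L)\delta'T$. Since $\delta'$ is arbitrary, (b) holds.
\end{proof}

\section{Metrics from admissible weights}\label{sec:metric}

The proposition in this section is a variant of the hyperbolic filling construction in \cite{CP} and \cite[Section 5]{MT1}. We smooth the weight at each scale, which allows a short direct proof. No compactness or doubling is assumed.

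Let $(K,d_2)$ be a metric space of diameter at most $1$. Fix $\alpha\in(0,10^{-3}]$ and $\eta\in(0,1/2]$, and put $W=\log(1/\eta)$. An \emph{$n$-chain} is a finite sequence $x_0,\dots,x_N$ in $K$ with $d_2(x_{i-1},x_i)\le6\alpha^n$ for all $i$. It is \emph{long} if $d_2(x_0,x_N)\ge\alpha^{n-1}/40$. A sequence of functions $\sigma_n\colon K\to[0,\infty)$, $n\ge1$, is an \emph{admissible weight} if
\begin{equation}\label{eq:adm}\tag{$\star$}
\sum_{i=0}^N\sigma_n(x_i)\ge1\qquad\text{for every $n\ge1$ and every long $n$-chain }x_0,\dots,x_N.
\end{equation}
We write
\[
\sigma_n^*(x)=\eta\vee\sup\{\sigma_n(y)\wedge1:y\in K,\ d_2(x,y)\le W\alpha^n\}.
\]

\begin{proposition}\label{prop:metric}
For every admissible weight there is a metric $\rho'$ on $K$, power quasisymmetric to $d_2$, such that
\[
\rho'(x,y)\le\prod_{j=1}^n\sigma_j^*(x)\qquad\text{whenever }d_2(x,y)\le\alpha^n.
\]
\end{proposition}

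\begin{proof}
Put
\[
\tau_n(x)=\eta\vee\sup_{y\in K}\bigl(\sigma_n(y)\wedge\tfrac12\bigr)e^{-d_2(x,y)/\alpha^n},\qquad\pi_n=\tau_1\cdots\tau_n,\qquad\pi_0=1.
\]
Then $\eta\le\tau_n\le1/2$ and $\sigma_n\wedge\frac12\le\tau_n\le\sigma_n^*$. The function $\log\tau_n$ is $\alpha^{-n}$-Lipschitz, so $\log\pi_n$ is $2\alpha^{-n}$-Lipschitz.

A \emph{string} from $x$ to $y$ is a non-empty sequence $(z_i,n_i)_{1\le i\le I}$ of points of $K$ and integer levels $n_i\ge0$ such that, with the radii $r_i=\alpha^{n_i}$,
\begin{equation}\label{eq:string}
d_2(x,z_1)\le r_1,\qquad d_2(z_i,z_{i+1})\le r_i+r_{i+1},\qquad d_2(z_I,y)\le r_I.
\end{equation}
Its \emph{cost} is $\sum_i\pi_{n_i}(z_i)$. Let $\rho'(x,y)$ be the infimum of the costs. This is a pseudometric, and the one-term string $(x,n)$ shows that $\rho'(x,y)\le\pi_n(x)$ if $d_2(x,y)\le\alpha^n$. We shall prove that
\begin{equation}\label{eq:lower}
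\rho'(x,y)\ge e^{-6}\pi_n(x)\qquad\text{if }d_2(x,y)>\alpha^n.
\end{equation}
It follows that $\rho'(x,y)\asymp\pi_n(x)$ when $\alpha^{n+1}<d_2(x,y)\le\alpha^n$. Since $\eta\le\pi_{n+1}/\pi_n\le1/2$, this makes $\rho'$ a metric power quasisymmetric to $d_2$.

Define an \emph{$N$-string} in the same way as a string, but with all levels at most $N$ and with the radii $r_i=\alpha^{n_i}+2\alpha^N$. Every string is an $N$-string for all large $N$. We \emph{claim} that if $N\ge1$ and $d_2(x,y)>\alpha^{N-1}$, then any $N$-string from $x$ to $y$ can be replaced by an $(N-1)$-string of no larger cost.

Each maximal run of terms of level $N$ is an $N$-chain. Cut it into consecutive blocks, ending a block at the first point at distance at least $\alpha^{N-1}/2$ from the first point of that block. Such blocks are \emph{complete}; the last block of a run may be incomplete. Every point of a block is within $0.6\alpha^{N-1}$ of its first point $z$, so $\pi_{N-1}\ge e^{-1.2}\pi_{N-1}(z)\ge\pi_{N-1}(z)/4$ on the block.

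Cut a complete block just before the distance from $z$ first reaches $j\alpha^{N-1}/20$, for $j=1,\dots,10$. This gives ten $N$-chains with disjoint index sets. Each has endpoints at distance at least $\alpha^{N-1}/20-12\alpha^N\ge\alpha^{N-1}/40$, so $\tau_N$ sums to at least $1/2$ on it by \eqref{eq:adm}. The cost of the block is therefore at least $\frac54\pi_{N-1}(z)$.

Replace each complete block by the single term $(z,N-1)$ and delete the incomplete blocks. The cost does not increase. It remains to check \eqref{eq:string} with the radii of an $(N-1)$-string, treating $x$ and $y$ as entries of radius zero. No radius has decreased, so only consecutive entries between which something was removed need attention.
\begin{itemize}
\item Suppose that the first entry is a new term $(z,N-1)$. The removed points lie in its own block and at most one incomplete block. So the distance to the next entry is at most $1.1\alpha^{N-1}+9\alpha^N$ plus the old radius of that entry. This suffices, as the new term has radius $3\alpha^{N-1}$.
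\item Otherwise, the removed points form a whole run consisting of one incomplete block. The distance between the two entries is at most the sum of their old radii plus $\alpha^{N-1}/2+6\alpha^N$. They cannot be $x$ and $y$, since $d_2(x,y)>\alpha^{N-1}$. So one of them is a term of level less than $N$, and its radius has grown by $2\alpha^{N-1}-2\alpha^N$, which suffices.
\end{itemize}
This proves the \emph{claim}.

If $d_2(x,y)>\alpha^n$, repeated use of the claim turns any string into an $n$-string of no larger cost. Its first term has $n_1\le n$ and $d_2(x,z_1)\le3\alpha^{n_1}$. Hence its cost is at least $\pi_{n_1}(z_1)\ge e^{-6}\pi_{n_1}(x)\ge e^{-6}\pi_n(x)$, which is \eqref{eq:lower}.
\end{proof}

\section{Constructing an admissible weight}\label{sec:weight}

Let $(d,D)$ be tame on $E$ with exponent $\chi$, and let $K\subset E$ have at least two points. Let $(d_1,d_2)$ be $(d,D)$ or $(D,d)$. Let $\rho$ be a metric on $K$ power quasisymmetric to $d_1$ with exponent $a$, and let $\varepsilon\in(0,1)$. By Lemma~\ref{lem:qs}, Definition~\ref{def:tame}(a) and compactness, we can fix $b\ge a/\chi$ such that
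\begin{equation}\label{eq:holder}
d_2^{\,b}\preceq\rho\qquad\text{and}\qquad\rho^b\preceq d_2\qquad\text{on }K\times K.
\end{equation}

The parameters are chosen in the following order. Put
\[
\theta=\varepsilon/(4b^2)<1/4,\qquad\delta=\chi\theta^2/18.
\]
Let $M$ and $k_0$ be given by Definition~\ref{def:tame}(b) for this $\delta$. From now on, ``regular'' means $(M,\chi)$-regular. Next take $\alpha$ sufficiently small, and put $\eta=\alpha^b$ and $W=b\log(1/\alpha)$. We assume in particular that $\alpha\le10^{-3}$ and $W\alpha<1$. \emph{Implicit constants in this section do not depend on $\alpha$, on $n$, or on the points considered.}

For a regular annulus $A=A(x,r)$ of size $\ell$, let $s_i=r$ if $d_i=d$, and $s_i=\ell$ if $d_i=D$. Let $g$ be its radial coordinate. Definition~\ref{def:regular} and Lemma~\ref{lem:annulus} give, for $i=1,2$,
\begin{gather}
\diam(A;d_i)\preceq s_i,\qquad d_i(u,v)\succeq s_i|g(u)-g(v)|^{1/\chi}\quad\forall u,v\in X,\label{eq:cross}\\
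d_1(u,v)/s_1\succeq\bigl(d_2(u,v)/s_2\bigr)^{1/\chi}\quad\forall u,v\in A.\label{eq:local}
\end{gather}

\begin{definition}
A level $n\ge1$ is \emph{good} for $x\in K$ if there is a regular annulus $A(x,r)$ with
\[
\alpha^{n-\theta}\le s_2\le\alpha^{n-2\theta}
\]
which, in the case $d_2=D$, also satisfies $\varphi(x,r)\le\alpha^{n-2\theta}$. We call such an annulus a \emph{witness} at level $n$.
\end{definition}

Since $(W+6)\alpha^\theta\to0$ as $\alpha\to0$, \eqref{eq:cross} shows that for small $\alpha$ the radial coordinate of any witness at level $n$ satisfies
\begin{equation}\label{eq:step}
d_2(u,v)\le(W+6)\alpha^n\quad\Longrightarrow\quad|g(u)-g(v)|\le1/100.
\end{equation}

\begin{lemma}\label{lem:good}
If $\alpha$ is small enough, there is $n_0\ge1$ such that for all $x\in K$ and $n\ge n_0$, at most $\theta n$ of the levels $n_0,\dots,n$ are not good for $x$.
\end{lemma}

\begin{proof}
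For $k\ge k_0$, put $\psi_k=2^{-k}$ if $d_2=d$, and $\psi_k=\varphi(x,2^{-k})$ if $d_2=D$. Call $k$ \emph{useful} if $A(x,2^{-k})$ is regular and $\log(\psi_k/\psi_{k+1})\ge\delta$. For useful $k$,
\begin{equation}\label{eq:useful}
\psi_{k+1}\asymp\psi_k\asymp s_2.
\end{equation}
This is clear if $d_2=d$. If $d_2=D$, Lemma~\ref{lem:annulus}(3) gives $\ell\preceq\psi_{k+1}\le\psi_k$ and $(1-e^{-\delta})\psi_k\le\psi_k-\psi_{k+1}\preceq\ell$.

Measure an interval $[s,t]$ by its logarithmic length $\log(t/s)$. The intervals $[\psi_{k+1},\psi_k]$ for which $k\in[k_0,T]$ is not useful have total length at most $2\delta T$. Indeed, the irregular ones contribute at most $\delta T$ by Definition~\ref{def:tame}(b), and each of the others has length less than $\delta$.

Take $T=\lceil(2/\chi)n\log(1/\alpha)\rceil$. By Definition~\ref{def:tame}(a), $\psi_T\preceq2^{-\chi T}$, and $\psi_{k_0}$ is bounded below uniformly in $x$. So if $n_0$ is large, then $T\ge k_0$ and $[\psi_{T+1},\psi_{k_0}]$ contains the disjoint intervals
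\[
I_j=[\alpha^{j-4\theta/3},\alpha^{j-5\theta/3}],\qquad n_0\le j\le n.
\]
If $I_j$ meets $[\psi_{k+1},\psi_k]$ for a useful $k$, then by \eqref{eq:useful} the annulus $A(x,2^{-k})$ is a witness at level $j$, provided $\alpha$ is small. Each $I_j$ has length $(\theta/3)\log(1/\alpha)$. So the number of levels which are not good is at most
\[
\frac{6\delta T}{\theta\log(1/\alpha)}\le\frac{18\delta n}{\chi\theta}=\theta n.\qedhere
\]
\end{proof}

We now make \eqref{eq:outline} precise. Pairs at distance less than $\alpha^n$ are included with a penalty, which prevents $\Gamma_n$ from dropping abruptly.

\begin{definition}
For $x\in K$, $n\ge0$ and $R>0$, put
\[
\Gamma_n^R(x)=\inf\Bigl\{\rho(y,z)\Bigl(1\vee\frac{\alpha^n}{d_2(y,z)}\Bigr)^b:\ y,z\in K,\ y\ne z,\ d_2(x,y)\le R\alpha^n\Bigr\},
\]
and write $\Gamma_n$ for $\Gamma_n^R$ with $R=2$. Say that $x$ is \emph{covered} at level $n$ if $n$ is good for some $c\in K$ with $d_2(x,c)\le W\alpha^n$. Define
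\[
\sigma_n(x)=\begin{cases}\alpha^{-3b\theta}\,\Gamma_n^{W+2}(x)\big/\Gamma_{n-1}^1(x)&\text{if $n\ge n_0$ and $x$ is covered at level $n$},\\1&\text{otherwise.}\end{cases}
\]
\end{definition}

By \eqref{eq:holder}, $\alpha^{bn}\preceq\Gamma_n^R(x)<\infty$, so $\sigma_n$ is well defined. Directly from the definition,
\begin{equation}\label{eq:drop}
\Gamma_n(x)\ge\alpha^b\,\Gamma_{n-1}(x).
\end{equation}

\begin{lemma}\label{lem:adm}
If $\alpha$ is small enough, the weight $(\sigma_n)$ satisfies \eqref{eq:adm}.
\end{lemma}

The proof has three steps. The first deals with thin necks: a witness of small $D$-size may enclose the entire chain, but this can only happen near one place on the chain. The second finds a point of large weight in each witness that the chain crosses. The third links these points together.

\begin{proof}
Let $P$ be a long $n$-chain. Stopping it when it first reaches distance $\alpha^{n-1}/40$ from its starting point, we may assume that $\diam(P;d_2)\le\alpha^{n-1}$. We may also assume that $n\ge n_0$ and that all points of $P$ are covered, since otherwise some term of the sum equals $1$.

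For each $x\in P$, choose a witness $A_x=A(c_x,r_x)$ at level $n$ with $d_2(x,c_x)\le W\alpha^n$. Write $g_x$ for its radial coordinate and $U_x=B_{r_x}(c_x;d)$. By \eqref{eq:step}, $g_x\le1/50$ at $x$ and at the neighbors of $x$ in the chain. In particular, these points lie in $U_x$.

\smallskip
\emph{Step 1. There is a subchain $P'$ of $P$, with endpoints $u,v$ satisfying $d_2(u,v)\ge\alpha^{n-1}/200$, such that $P\not\subset U_x$ for all $x\in P'$.}

Let $S=\{x\in P:P\subset U_x\}$. If $S$ is empty, take $P'=P$. This is always the case when $d_2=d$, for then $r_x\le\alpha^{n-2\theta}$.

Suppose that $d_2=D$, and let $x,x'\in S$ with $r_{x'}\le r_x$. Since $\varphi(c_x,r_x)\le\alpha^{n-2\theta}$, there is a path from $x$ to $X\setminus U_x$ of $D$-length at most $2\alpha^{n-2\theta}$. This path starts in $U_{x'}$. Its $d$-diameter is at least $0.98r_x\ge0.98r_{x'}$, so it does not lie in $B_{r_{x'}/100}(c_{x'};d)$. Therefore it meets $A_{x'}$. The corresponding path from $x'$ also meets $A_{x'}$. By \eqref{eq:cross}, $D(x,x')\preceq\alpha^{n-2\theta}$.

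Thus $\diam(S;D)\preceq\alpha^{n-2\theta}$, which is negligible compared with $\alpha^{n-1}$. One endpoint of $P$ is at distance at least $\alpha^{n-1}/80$ from a given point of $S$. Follow $P$ from that endpoint until it first reaches distance $\alpha^{n-1}/200$ from the endpoint. For small $\alpha$, this subchain avoids $S$.

\smallskip
\emph{Step 2. For each $x\in P'$ there are $p_x\in P\cap U_x\cap A_x$ and $w_x>0$ such that, with $s_1$ the size of $A_x$ for $d_1$,}
\begin{gather}
\Gamma_n^{W+2}(p_x)\succeq\alpha^{2b\theta}w_x,\label{eq:heavy}\\
\rho(p_x,y)\preceq w_x\quad\text{for all }y\in K\text{ with }d_1(p_x,y)\preceq s_1.\label{eq:reach}
\end{gather}

The function $g=g_x$ takes a value at most $1/50$ on $P$, and a value at least $1$ by Step 1. By \eqref{eq:step} it changes by at most $1/100$ at each step. So there are $p,q\in P$ with $g(p)\in[0.4,0.5]$ and $g(q)\in[0.8,0.9]$. By \eqref{eq:cross}, $d_1(p,q)\asymp s_1$. Put $p_x=p$ and $w_x=\rho(p,q)$. Then \eqref{eq:reach} follows from quasisymmetry.

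To prove \eqref{eq:heavy}, let $y\ne z$ be points of $K$ with $d_2(p,y)\le(W+2)\alpha^n$, and put $t=1\wedge(d_2(y,z)/s_2)$. By \eqref{eq:step}, $g(y)\in[0.39,0.51]$. Hence $y\in A_x$ and $d_1(y,p)\preceq d_1(p,q)$. We have
\[
d_1(y,z)\succeq s_1t^{1/\chi}.
\]
Indeed, this follows from \eqref{eq:local} if $z\in A_x$. Otherwise $|g(y)-g(z)|\ge1/3$, and it follows from \eqref{eq:cross}. Lemma~\ref{lem:qs} now gives $\rho(y,z)\succeq w_xt^{a/\chi}\ge w_xt^b$. Finally,
\[
t\Bigl(1\vee\frac{\alpha^n}{d_2(y,z)}\Bigr)\ge\frac{\alpha^n}{s_2}\ge\alpha^{2\theta},
\]
which proves \eqref{eq:heavy}.

\smallskip
\emph{Step 3. Linking the witnesses.}

Go through the balls $U_x$, $x\in P'$, in order of decreasing radius, selecting each one that is disjoint from those already selected. Every $U_x$ is then contained in $3U$ for a selected ball $U$, where $3U$ is the concentric ball with three times the radius. Any two consecutive points of $P'$ lie in a common $U_x$, and so in a common $3U$. Hence there are distinct selected balls $U_1,\dots,U_J$ with
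\[
u\in3U_1,\qquad v\in3U_J,\qquad3U_i\cap3U_{i+1}\ne\emptyset\quad(1\le i<J).
\]
Write $c_i,r_i,A_i,p_i,w_i$ for the associated objects. The points $p_i$ are distinct, because the balls $U_i$ are disjoint.

If $r_{i+1}\le r_i$, then $r_i\le d(c_i,\cdot)<7r_i$ on $U_{i+1}$. So $U_{i+1}\subset A_i$, and in particular $p_{i+1}\in A_i$. By \eqref{eq:cross} and \eqref{eq:reach}, $\rho(p_i,p_{i+1})\preceq w_i$. If $r_{i+1}>r_i$, the same argument gives $\rho(p_i,p_{i+1})\preceq w_{i+1}$. Consequently $\rho(p_1,p_J)\preceq\sum_iw_i$.

We claim that there are $u',v'\in P$ with
\begin{equation}\label{eq:pair}
d_2(u',v')\ge\alpha^{n-1}/400\qquad\text{and}\qquad\rho(u',v')\preceq\sum_{i=1}^Jw_i.
\end{equation}
Note that $d(u,p_1)\le4r_1$ and $d(v,p_J)\le4r_J$. If $d_1=d$, then \eqref{eq:reach} gives $\rho(u,p_1)\preceq w_1$ and $\rho(v,p_J)\preceq w_J$, and we take $(u',v')=(u,v)$. If $d_2=d$, then $r_1,r_J\le\alpha^{n-2\theta}$, and we take $(u',v')=(p_1,p_J)$.

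As $\diam(P;d_2)\le\alpha^{n-1}$, the pair $(u',v')$ is allowed in the infimum defining $\Gamma_{n-1}^1(p)$ for every $p\in P$. So \eqref{eq:pair} gives $\Gamma_{n-1}^1(p)\preceq\sum_iw_i$. Together with \eqref{eq:heavy}, this yields
\[
\sum_{i=1}^J\sigma_n(p_i)\succeq\alpha^{-3b\theta}\,\frac{\alpha^{2b\theta}\sum_iw_i}{\sum_iw_i}=\alpha^{-b\theta}.
\]
The implicit constant does not depend on $\alpha$, so the sum is at least $1$ when $\alpha$ is small.
\end{proof}

\begin{lemma}\label{lem:product}
For all $x\in K$ and $n\ge n_0$,
\[
\prod_{j=1}^n\sigma_j^*(x)\le\alpha^{-4b\theta n}\,\frac{\Gamma_n(x)}{\Gamma_{n_0-1}(x)}.
\]
\end{lemma}

\begin{proof}
Suppose that $j\ge n_0$ is good for $x$, and let $y\in K$ satisfy $d_2(x,y)\le W\alpha^j$. Then $y$ is covered at level $j$. Comparing the ranges of the infima, and using $W\alpha<1$, we get
\[
\Gamma_j^{W+2}(y)\le\Gamma_j(x)\qquad\text{and}\qquad\Gamma_{j-1}^1(y)\ge\Gamma_{j-1}(x).
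\]
By \eqref{eq:drop}, also $\eta\le\Gamma_j(x)/\Gamma_{j-1}(x)$. Hence
\[
\sigma_j^*(x)\le\alpha^{-3b\theta}\,\Gamma_j(x)/\Gamma_{j-1}(x).
\]
If $j$ is not good for $x$, then \eqref{eq:drop} gives $\sigma_j^*(x)\le1\le\alpha^{-b}\Gamma_j(x)/\Gamma_{j-1}(x)$. By Lemma~\ref{lem:good} there are at most $\theta n$ such levels in $[n_0,n]$. Multiplying these bounds, and using $\sigma_j^*\le1$ for $j<n_0$, proves the lemma.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We may assume that $K$ has at least two points, and we use the notation of Section~\ref{sec:weight}. Fix $\alpha$ small enough for the lemmas there; constants may now depend on $\alpha$. On $K$, the metric $d_2\wedge1$ is bi-Lipschitz to $d_2$, and it defines the same long chains and the same functions $\sigma_n^*$. So Lemma~\ref{lem:adm} and Proposition~\ref{prop:metric} give a bounded metric $\rho'$ on $K$ which is power quasisymmetric to $d_2$.

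Let $x,y\in K$ with $\alpha^{n+1}<d_2(x,y)\le\alpha^n$ and $n\ge n_0$. Using the pair $(x,y)$ in the definition of $\Gamma_n(x)$ gives $\Gamma_n(x)\le\alpha^{-b}\rho(x,y)$. Also $\Gamma_{n_0-1}$ is bounded below on $K$. By Proposition~\ref{prop:metric}, Lemma~\ref{lem:product} and \eqref{eq:holder},
\[
\rho'(x,y)\preceq d_2(x,y)^{-4b\theta}\rho(x,y)\preceq\rho(x,y)^{1-4b^2\theta}=\rho(x,y)^{1-\varepsilon}.
\]
If $d_2(x,y)>\alpha^{n_0}$, the same bound holds because $\rho(x,y)$ is bounded below. This is the conclusion of Theorem~\ref{thm:gauge}.

Now let $K$ be connected and let $\rho$ be any metric in the gauge of $d_1$ on $K$. It is power quasisymmetric to $d_1$. The metric $\rho'$ just constructed satisfies $\dim_H(K,\rho')\le\dim_H(K,\rho)/(1-\varepsilon)$. Taking the infimum over $\rho$ and $\varepsilon$ gives $\Cdim(K,d_2)\le\Cdim(K,d_1)$. This holds for both orderings of the two metrics, so $\Cdim(K,D)=\Cdim(K,d)$.
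\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:gauge}]
By Theorem~\ref{thm:det}, it suffices to show that $(d,D_\Phi)$ is almost surely tame on $\widehat\BC$. On $\BC\setminus\{0\}$ we have $\Phi=h+f$ with $f$ continuous. A length metric agrees locally with its internal metric on any open set. So (III) shows that $D_\Phi$ is locally bi-Lipschitz to $D_h$ on $\BC\setminus\{0\}$.

By Proposition~\ref{prop:tame}, the following holds almost surely: for every round metric $d$ in the conformal class, $(d,D_\Phi)$ is tame on every compact set avoiding the two marked points. This statement does not depend on the embedding of the marked surface. It therefore also holds when the marked points are replaced by two independent samples from the area measure. Almost surely, neither sample is $0$ or $\infty$. Then $\widehat\BC$ is the union of a compact set avoiding the first pair and a compact set avoiding the second, and so $(d,D_\Phi)$ is tame on $\widehat\BC$.
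\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:highdim}]
Apply Proposition~\ref{prop:tame} with $X=U=\BR^m$, and then Theorem~\ref{thm:det}. The Euclidean cube has conformal dimension $m$, since its topological and Hausdorff dimensions both equal $m$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For (1), apply Theorems~\ref{thm:main} and~\ref{thm:gauge} with $K=\widehat\BC$ and $\rho=d$. For (2), a geodesic is isometric to an interval in the metric $D_\Phi$. Apply Theorem~\ref{thm:main} to the geodesic, and Theorem~\ref{thm:gauge} with $K=\widehat\BC$ and $\rho=D_\Phi$. Assertion (3) follows from Theorem~\ref{thm:main} and the fact that the gasket has conformal dimension $1$ \cite{TW}.

For (4), every non-degenerate continuum in the round sphere has conformal dimension in $[1,2]$, and a segment and a square attain the two endpoints. Let $F\subset[0,1]$ be an Ahlfors regular Cantor set of dimension $s\in(0,1)$. Then $F\times[0,1]$ has conformal dimension $1+s$ \cite{Ty}. The continuum $(F\times[0,1])\cup([0,1]\times\{0\})$ contains this set and has Hausdorff dimension $1+s$, so its conformal dimension is also $1+s$. Theorem~\ref{thm:main} transfers these statements to $D_\Phi$.
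\end{proof}

\end{document}
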